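\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\mcO{\mathcal{O}}
\def\mcL{\mathcal{L}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{The Severi problem for primitive classes on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a general primitively polarized $K3$ surface $(Y,L)$ of genus $g$, the $\delta$-nodal curves in $|L|$ form an irreducible family for every $\delta\leq g-1$. This contains the theorem of Bruno and Lelli-Chiesa, which gives connectedness of the closure for $\delta\leq g-1$ and irreducibility for $\delta\leq g-4$. The proof specializes $Y$ to a smooth elliptic $K3$ surface, where the problem becomes a computation with polynomials in one variable.
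\end{abstract}

\maketitle

\section{Introduction}

Let $(Y,L)$ be a smooth polarized complex surface. Its {\em Severi variety} $V_\delta(Y,L)\subset |L|$ consists of the integral curves having $\delta$ nodes and no other singular point, and the {\em Severi problem} asks whether it is irreducible. Harris \cite{Ha} gave a positive answer for the plane, and Tyomkin \cite{Tyo} for Hirzebruch surfaces. For a primitive class on a general abelian surface, the irreducible components were determined by Zahariuc \cite{Za}.

On a general $K3$ surface of genus $g$ the variety $V_\delta(Y,L)$ has dimension $g-\delta$. For $\delta=g$ it is a finite set with more than one point, and the following is expected in all other cases.

\begin{conj}\label{conj}
The Severi varieties of positive dimension on a general polarized $K3$ surface are irreducible.
\end{conj}

We prove this for primitive polarizations.

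\begin{thm}\label{main}
Let $(Y,L)$ be a general primitively polarized $K3$ surface of genus $g\geq 2$, and let $0\leq\delta\leq g-1$. Then $V_\delta(Y,L)$ is irreducible. In particular, its closure in $|L|$ is connected.
\end{thm}

Irreducibility for small $\delta$, up to about $g/4$, is due to Keilen \cite{Kei}, Kemeny \cite{Ke} and Ciliberto--Dedieu \cite{CD2}. The main theorem of Bruno and Lelli-Chiesa \cite{BLC} states that the closure is connected for $\delta\leq g-1$ and that $V_\delta(Y,L)$ is irreducible for $\delta\leq g-4$. Their argument goes through Halphen surfaces, stable maps to expanded degenerations, degeneracy loci on Hilbert schemes, and Chen's theorems on nodality. None of these is needed here, and the three values $g-3\leq\delta\leq g-1$ require no separate treatment.

Let $\mathcal F_g$ be the moduli stack of primitively polarized $K3$ surfaces of genus $g$; it is smooth and irreducible. Every component of the universal Severi variety $\mathcal V_{g,\delta}$ dominates $\mathcal F_g$ by \cite{FKPS}, so the theorem has the following consequence (see \cite{CD1} for low genus).

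\begin{cor}
The universal Severi variety $\mathcal V_{g,\delta}$ is irreducible for $g\geq 3$ and $0\leq\delta\leq g-1$.
\end{cor}

\subsection{Strategy and organization of the paper}
Set $h=g-\delta$. In Section \ref{limits} we specialize $Y$ to an elliptic $K3$ surface with a section and $24$ nodal fibres. A general limit of curves of genus $h$ is a {\em comb}. It consists of the section, $h$ isogenies onto smooth fibres, and some rational trees covering nodal fibres. A comb without trees is a smooth point of the space of stable maps, so it is a limit of at most one component of the Severi variety. We show that all components have one such comb in common.

To pass from one comb to another, we push an isogeny into a nodal fibre $N$ and ask how it can come out. Section \ref{local} shows that, after rescaling, a curve close to $N$ has equation
$$P(\xi)=zP(\xi-1)$$
for a polynomial $P$, and describes $P$ when the genus near $N$ is $0$ or $1$. In Section \ref{irreducibility} we consider the function $q$ which smooths the node acquired by the elliptic curve. Since $q$ has a zero, the isogeny can come out cyclic, and a cyclic one can come out with degree $1$. Since a suitable power of $q$, divided by the parameter of the family, has no pole, a cyclic isogeny can also absorb the whole tree over $N$. These moves suffice.

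The closest earlier arguments are those of Bryan--Leung and Chen. The specialization, the combs and the passage to the universal cover of $N$ come from \cite{BL}, whose admissible sequences are the model for our admissible polynomials. The blow-up along $N$, with its twisted exceptional surface, comes from \cite{Ch2}. Fixing $h-1$ fibres and finding curves of lower genus by means of a boundary divisor of the moduli space of curves is the method of \cite{Ch3}. Zahariuc \cite{Za} also connects combs, on a product of elliptic curves, where there are no singular fibres. Finally, the equation above has the form of a trigonometric Calogero--Moser spectral curve \cite{DP}, and the rational function in Lemma \ref{neck} is familiar from Kerov's work on Young diagrams \cite{Ker}; we use no result from these two papers.

\subsection{Preliminaries}
Besides the basic theory of stable maps, we use three classical results.

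\begin{prop}[\cite{MM,Ch1,DS}]\label{dimension}
For general $(Y,L)\in\mathcal F_g$ and $0\leq\delta\leq g$, the variety $V_\delta(Y,L)$ is nonempty of pure dimension $g-\delta$.
\end{prop}

\begin{thm}[{\cite[Part II]{Mo}}]\label{monodromy}
For an elliptic $K3$ surface with $24$ nodal fibres, the monodromy group acting on the first homology of a smooth fibre is $\mathrm{SL}_2(\ZZ)$.
\end{thm}

The third is the description, due to Brieskorn and Tyurina, of the deformations of a resolved singularity of type $A$.

\begin{thm}[{\cite{Br,Tyu}, cf.\ \cite[\S\S 3--4]{KM}}]\label{brieskorn}
Consider a smooth family of complex surfaces over a disc $\Delta$ with coordinate $t$, whose central fibre contains a chain $R_a,\dots,R_{a'-1}$ of smooth rational $(-2)$-curves. There are holomorphic functions $b_a(t),\dots,b_{a'}(t)$ vanishing at $0$ such that, near the chain, the family is isomorphic to the one glued from charts $\CC^2\times\Delta$ with coordinates $(u_j,v_j,t)$, $a\leq j\leq a'$, by the rules
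$$u_jv_{j+1}=1,\qquad u_jv_j+b_j(t)=u_{j+1}v_{j+1}+b_{j+1}(t).$$
The curve $R_j$ is the closure of $\{v_j=t=0\}$.
\end{thm}

Homology has integer coefficients, and local arguments take place in the analytic topology. The genus of a nodal curve that is the source of a map, or a part of it, is its arithmetic genus.

\section{Limits of Severi varieties on an elliptic $K3$ surface}\label{limits}

Fix $g\geq3$ and $h=g-\delta\geq1$. Let $\pi:S\to\PP^1$ be an elliptic $K3$ surface with a section $\Gamma$ and $24$ nodal fibres $N_1,\dots,N_{24}$. If $F$ is a fibre, $L_0:=\mcO_S(\Gamma+gF)$ is a primitive polarization of genus $g$, and the members of $|L_0|$ are the sums of $\Gamma$ and $g$ fibres.

A line bundle on $S$ extends along a first order deformation exactly when its Chern class is orthogonal to the Kodaira--Spencer class. Since $c_1(L_0)$ and $c_1(F)$ are independent, there is a family $(\Y,\mcL)$ of polarized $K3$ surfaces over a smooth irreducible curve $T$, with fibre $(S,L_0)$ over a point $0$, such that:
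\begin{itemize}
\item[(a)] $\mcO_S(F)$ does not extend to the first order neighbourhood of $S$ in $\Y$;
\item[(b)] on the other fibres all curves in $|L_t|$ are integral, Proposition \ref{dimension} holds, and $V_\delta(Y_t,L_t)$ has as many components as for a general point of $\mathcal F_g$.
\end{itemize}
From now on $t$ denotes a local coordinate of $T$ at $0$.

After a finite base change $T'\to T$, all components of the Severi variety of the generic fibre are geometrically irreducible. Fix a point of $T'$ over $0$, to which all central fibres will refer, and let $W$ be one of these components. Denote by $\W$ the normalization of the closure of $W$ in the relative linear system over $T'$. Its central fibre $\W_0$ is compact, has pure dimension $h$, and is finite over $|L_0|$. We write $C_o\in|L_0|$ for the image of $o\in\W_0$.

Let $\M\to T'$ be the coarse moduli space of genus $h$ stable maps to the fibres in the class of $\mcL$. Normalizing curves gives a rational map $\W\dashrightarrow\M$; let $\widehat\W\subset\W\times\M$ be the closure of its graph. We say that a stable map $f$ {\em lies over} $o\in\W$ if $(o,f)\in\widehat\W$. Its image cycle is then the divisor defined by $o$. By Zariski's Main Theorem, the maps over a given point form a connected set.

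Let $f:X\to S$ be a stable map with $f_*[X]\in|L_0|$. One component of $X$ maps isomorphically to $\Gamma$ and the others map into fibres. For each fibre $F$, the set $f^{-1}(F)$ is either a point or a connected curve attached to that component at one point; we call it the {\em tooth} over $F$. The genera of the teeth add up to the genus of $X$. Set
$$\Lambda_F(f):=\operatorname{Im}\big(H_1(f^{-1}(F))\to H_1(F)\big).$$
If $\Lambda_F(f)\neq0$, the tooth has positive genus. This happens whenever $F$ is a smooth fibre contained in $f(X)$. If the tooth over such a fibre has genus $1$, then by stability it is a smooth elliptic curve, namely the source of the isogeny defined by $\Lambda_F(f)$.

\begin{lem}\label{continuity}
Let $o\in\W_0$ and let $F$ be any fibre. The group $\Lambda_F(o):=\Lambda_F(f)$ is the same for all maps $f$ over $o$. Let $\DD$ be a small disc around $\pi(F)$, so that $H_1(\pi^{-1}\DD)=H_1(F)$. If $o'\in\W_0$ is close enough to $o$, the images of the groups $\Lambda_{F'}(o')$, for $F'\subset\pi^{-1}\DD$, generate $\Lambda_F(o)$.
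\end{lem}

\begin{proof}
For any $f$, the set $(\pi f)^{-1}\DD$ is a disc with teeth attached. Hence the image $\Lambda_\DD(f)$ of its first homology in $H_1(F)$ is generated by the $\Lambda_{F'}(f)$. If $f$ lies over $o$, then $\Lambda_\DD(f)=\Lambda_F(f)$, because the other teeth over $\DD$ are contracted.

Let $f$ lie over $o$, and let $f'$ be a stable map to $S$ close to $f$. To compare $\Lambda_\DD(f')$ with $\Lambda_\DD(f)$ we may shrink $\DD$ so that no tooth of $f$ of positive dimension lies over its boundary, since this only removes contracted teeth. Over $\DD$, the map $f'$ is then homotopic to the composition of $f$ with a map pinching some circles to nodes. Pinching is surjective on $H_1$, so $\Lambda_\DD(f')=\Lambda_\DD(f)$. Both assertions follow, because $\widehat\W\to\W$ is proper with connected fibres.
\end{proof}

A divisor $C_o$ contains at most $h$ distinct smooth fibres. We call $o$ a {\em comb} if it contains exactly $h$, say $F_1,\dots,F_h$. Combs exist because $\dim\W_0=h$. For a comb, the teeth over the $F_i$ have genus $1$ and the others have genus $0$. Its {\em type} is
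$$(G_1,\dots,G_h;\,n_1,\dots,n_{24}),$$
where the finite groups $G_i:=H_1(F_i)/\Lambda_{F_i}(o)$ are taken up to isomorphism and order, and $n_j$ is the multiplicity of $N_j$ in $C_o$. The multiplicity of $F_i$ is $|G_i|$, so $\sum|G_i|+\sum n_j=g$.

\begin{lem}\label{types}
Suppose that $\W_0$ contains a comb of type $(G_1,\dots,G_h;n_1,\dots,n_{24})$. Choose any distinct smooth fibres $F_i$ and any subgroups $\Lambda_i\subset H_1(F_i)$ with quotients isomorphic to $G_i$. Then $\W_0$ contains a comb $o$ of the same type with $\Lambda_{F_i}(o)=\Lambda_i$ for all $i$.
\end{lem}

\begin{proof}
The possible choices $\{(F_i,\Lambda_i)\}$ form a finite covering space $H$ of the space of $h$-element sets of smooth fibres. By the Smith normal form, $\mathrm{SL}_2(\ZZ)$ acts transitively on the subgroups of $\ZZ^2$ with a given finite quotient. Moving one fibre at a time and using Theorem \ref{monodromy}, we see that $H$ is a connected manifold of dimension $h$.

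By Lemma \ref{continuity}, combs form an open subset of $\W_0$ on which the type is locally constant, and those of the given type map holomorphically to $H$. This map has finite fibres. It is also proper: if the data of a sequence of combs converge in $H$, then any limit point in $\W_0$ is a comb, necessarily of the same type. Its image is therefore a closed analytic subset of dimension $h$, that is, all of $H$.
\end{proof}

\section{Curves near a nodal fibre}\label{local}

In this section we work with the family $\Y\to T$ and fix a nodal fibre $N\subset S$, with ideal $I\subset\mcO_\Y$. Let $y$ be an affine coordinate on $\PP^1$ vanishing at $\pi(N)$. We identify $H^0(L_0)$ with the polynomials in $y$ of degree at most $g$.

\subsection{Local equations}
Take a neighbourhood of $N$ in $\Y$ which retracts onto $N$, and pass to its universal cover. The preimage of $N$ is an infinite chain of $(-2)$-curves $R_j$, whose ideal we still call $I$. A generator $\gamma$ of the deck group sends $R_j$ to $R_{j+1}$. Put $M:=g+1$ and apply Theorem \ref{brieskorn} to a subchain extending well beyond $R_{-M}$ and $R_M$; we will stay away from its ends. The origin of the $j$-th chart is the node $\nu_j:=R_{j-1}\cap R_j$. We may assume that $b_0=0$, and that the coordinate $z:=u_0$ on $R_0$ takes the value $1$ over $\Gamma\cap N$.

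The functions $u_jv_j+b_j$ glue to a function $x$, and $I=(x,t)$. On the central fibre $x/y$ is a unit, hence constant along the chain; we rescale $y$ to make this constant $1$. The functions $U:=u_M$ and $V:=v_{-M}$ are holomorphic on all charts with $|j|\leq M$, and
\begin{equation}\label{UV}
U=z\prod_{j=1}^{M}(x-b_j),\qquad UV=\prod_{j=-M}^{M}(x-b_j).
\end{equation}

The next lemma is a form of \cite[Prop. 2.1]{Ch2}.

\begin{lem}\label{shift}
After multiplying $t$ by a constant, we have $\gamma^*x\equiv x+t$ modulo $I^2$, and $b_j(t)=jt+O(t^2)$.
\end{lem}

\begin{proof}
Since $y$ is $\gamma$-invariant, $\gamma^*x\equiv x+\lambda t$ modulo $I^2$, where $\lambda$ is a holomorphic function on a compact connected curve, hence a constant. If $\lambda=0$, the ideal $(x,t^2)$ descends to $\Y$. It extends the Cartier divisor $N$ to the first order neighbourhood of $S$, contrary to (a). So we may take $\lambda=1$. At $\nu_j$ one has $dx=b_j'(0)\,dt$, and therefore $b_{j+1}'(0)=b_j'(0)+1$.
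\end{proof}

A section $\sigma$ of $I^i\mcL$ induces a section of $\operatorname{Sym}^i(I/I^2)\otimes\mcO_N(\Gamma\cap N)$ on $N$. Its pullback to $R_0$ can be written as $(P-z\widetilde P)/(1-z)$, where $P$ and $\widetilde P$ are forms of degree $i$ in $x,t$. The points $z=0$ and $z=\infty$ of $R_0$ are identified by $\gamma$, so $P=\gamma^*\widetilde P$. By Lemma \ref{shift}, the pullback is
\begin{equation}\label{symbol}
\frac{P(x,t)-zP(x-t,t)}{1-z}.
\end{equation}
We call $P$ the {\em symbol} of $\sigma$ in degree $i$. It vanishes exactly when $\sigma$ is a section of $I^{i+1}\mcL$, and $P(y,0)$ is the term of degree $i$ in the polynomial $\sigma|_S$.

\begin{lem}\label{basis}
Over $\mcO_{T,0}$, the sections of $\mcL$ have a basis $\sigma_0,\dots,\sigma_g$ such that $\sigma_j|_S=y^j$, and $\sigma_j$ is a section of $I^j\mcL$ with symbol $x^j$.
\end{lem}

\begin{proof}
Assume that $\sigma_0,\dots,\sigma_{j-1}$ have been found. As $H^1(L_0)=0$, we can extend $y^j$ to a section $\sigma$. Suppose that $\sigma$ lies in $I^i\mcL$ with $i\leq j$. Modulo $t$, its symbol is $0$ if $i<j$ and $x^j$ if $i=j$. By subtracting a linear combination of the $t^{i-l}\sigma_l$ with $l<i$, we remove all terms of the symbol divisible by $t$. Doing this for $i=0,\dots,j$ produces $\sigma_j$.
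\end{proof}

\subsection{The shape of a degenerating family}
By an {\em arc} we mean a family of integral curves $C_\tau\in|L_{t(\tau)}|$ over a small punctured disc, given by
$$\sigma=\sum_{j=0}^g a_j(\tau)\sigma_j,\qquad a_n=1,\qquad t(0)=a_0(0)=\dots=a_{n-1}(0)=0,$$
where $n\geq1$, the functions $t$ and $a_j$ are holomorphic on the whole disc $\Delta$, and $t\not\equiv0$. Thus $N$ has multiplicity $n$ in the limit divisor. We freely replace $\tau$ by a root, and so assume that
$$r:=\min\Big\{\ord t,\ \frac{\ord a_j}{n-j}\ \ (j<n)\Big\}$$
is an integer. The {\em shape} of the arc is the pair $(\eta,P)$ given by
$$\eta:=\frac{t}{\tau^r}\Big|_{\tau=0},\qquad P(\xi):=\sum_{j=0}^n\frac{a_j}{\tau^{r(n-j)}}\Big|_{\tau=0}\,\xi^j.$$
Here $P$ is monic and $(\eta,P)\neq(0,\xi^n)$. Up to rescaling $\tau$, the shape is the limit of $[t:a_{n-1}:\dots:a_0]$ in the weighted projective space $\PP(1,1,2,\dots,n)$. If $\eta\neq0$, we choose $\tau$ so that $t=\tau^r$; hence $\eta\in\{0,1\}$.

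Let $\Y'$ be the blow-up of $\Y\times_T\Delta$ along the ideal $J$ generated by $I$ and $\tau^r$, which is locally $(x,\tau^r)$. Its central fibre is $S\cup Q$, with $Q$ a $\PP^1$-bundle over $N$. The pullback of $Q$ to the chain is trivialized by $\xi=x/\tau^r$, and $\gamma^*\xi=\xi+\eta$. The surfaces $S$ and $Q$ meet along $\xi=\infty$.

The section $\sigma$ lies in $J^n\mcL$. By \eqref{symbol} and Lemma \ref{basis}, the limit of the curves $C_\tau$ in $\Y'$ is given on the normalization $R_0\times\PP^1$ of $Q$ by the equation of bidegree $(1,n)$
\begin{equation}\label{limit}
P(\xi)=zP(\xi-\eta).
\end{equation}
This curve consists of the graph of the rational function
$$z=Z_P(\xi):=\frac{P(\xi)}{P(\xi-\eta)},$$
with multiplicity one, and of the lines $\xi=\ell$, where $\ell\in\CC$ is a common root of $P(\xi)$ and $P(\xi-\eta)$.

By semistable reduction, the normalizations of the $C_\tau$ are the fibres of a smooth surface $\X\to\Delta$ which maps to $\Y'$ and whose central fibre $X_0$ is reduced with simple normal crossings. The map $X_0\to S$ differs from the stable limit $f$ of the normalizations only by contracted rational curves, which affect neither the genera of the teeth nor the groups $\Lambda_F$.

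Exactly one component $D$ of $X_0$ dominates the graph of $Z_P$, and $\xi$ identifies $D$ with $\PP^1$. Every other component maps either into $S$ or into $Q\setminus S$. The connected components of the union of those of the second kind will be called {\em inner curves}. An inner curve $B$ meets the rest of $X_0$ only at finite points of $D$, and $\xi$ is constant along any lift of a path in $B$. The tooth over $N$ consists of $D$, the inner curves, and possibly a curve attached at $\infty\in D$ and contracted to $\Gamma\cap N$. An inner curve contributes $p_a(B)+\#(B\cap D)-1$ to the genus of the tooth. We call it a {\em twig} if this number is $0$, that is, if it is a rational tree meeting $D$ once.

\begin{lem}\label{twig}
Let $\ell\in\CC$ be a point of $D$ at which either a twig $B$ or nothing is attached. Then
$$0\leq\ord_\ell\Big(Z_P\prod_{j=1}^M(\xi-j\eta)\Big)\leq\ord_\ell\prod_{j=-M}^M(\xi-j\eta).$$
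If $\ell\notin\eta\ZZ$, the twig is contracted to a point of $N$.
\end{lem}

\begin{proof}
If nothing is attached, let $B$ be the point $\ell$. Since $B$ is simply connected, a neighbourhood of $B$ in $\X$ lifts to the universal cover, with $D$ going to $R_0$. As $B$ has degree at most $g$ over $N$, the lift stays in the charts with $|j|\leq M$. Thus $U$, $V$ and $\xi$ are holomorphic near $B$. They descend to the smooth surface germ obtained by blowing down $B$, on which $(\xi-\ell,\tau)$ are coordinates.

By \eqref{UV} and Lemma \ref{shift}, the function $U':=U/\tau^{rM}$ restricts on $D$ to $Z_P\prod_{j=1}^M(\xi-j\eta)$. Hence $U'$ is holomorphic and not divisible by $\tau$. Since
$$UV=\tau^{r(2M+1)}\prod_{j=-M}^M(\xi-b_j/\tau^r),$$
unique factorization shows that $U'$ divides the product on the right. Setting $\tau=0$ gives the inequalities.

If $\ell\notin\eta\ZZ$, all the factors $\xi-b_j/\tau^r$ are units. Then $U'$ is a unit, and so is $u_0=z$ by \eqref{UV}. Hence $u_0$ and $v_0=x/u_0$ are holomorphic near $B$. So $B$ maps into a single affine chart and is contracted.
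\end{proof}

Now take $\eta=1$ in the definition of $Z_P$. For every monic polynomial $P$ we have
\begin{equation}\label{orders}
\ord_\ell Z_P=\ord_\ell P-\ord_{\ell-1}P.
\end{equation}
Put $\Pi:=\prod_{j=1}^M(\xi-j)$. We call $P$ {\em admissible} if $\Pi Z_P$ is a polynomial whose roots are simple and belong to $\ZZ$. By \eqref{orders}, the roots of an admissible polynomial are integers, so there are only countably many such polynomials.

\begin{prop}\label{shapes}
Consider an arc with shape $(\eta,P)$ and stable limit $f$. Assume either that the tooth over $N$ has genus $0$, or that it has genus $1$ and $\Lambda_N(f)$ has finite index $k$ in $H_1(N)\simeq\ZZ$.
\begin{itemize}
\item[(i)] If $\eta=0$, the tooth has genus $1$ and $P$ has exactly one nonzero root, possibly multiple.
\item[(ii)] If the tooth has genus $0$, then $\eta=1$ and $P$ is admissible.
\item[(iii)] If $\eta=1$ and $P$ has a root outside $\ZZ$, the tooth has genus $1$ and
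$$P=A_c^{\,m}P_1,\qquad A_c:=(\xi-c)(\xi-c-1)\cdots(\xi-c-k+1),$$
with $c\notin\ZZ$, $m\geq1$ and $P_1$ admissible. The only inner curve which is not a twig is a rational tree joining the points $c$ and $c+k$ of $D$.
\end{itemize}
\end{prop}

\begin{proof}
If $\eta=0$, then $Q=N\times\PP^1$, and each root $\ell$ of $P$ gives a component $N\times\{\ell\}$ of the limit curve. For $\ell\neq0$, Lemma \ref{twig} shows that it is covered by an inner curve which is not a twig. Different roots give different inner curves, and $P\neq\xi^n$. This proves (i).

In genus $0$ all inner curves are twigs, so (ii) follows from (i) and Lemma \ref{twig}.

In (iii) the genus is $1$ by (ii). A smooth curve mapping to $N$ induces the zero map on $H_1$. Hence the dual graph of the tooth has a cycle, which winds $k$ times around $N$ and accounts for the whole genus. Along a lift of this cycle $\xi$ changes by $\pm k$, so the cycle lies neither in an inner curve nor in the contracted curve at $\infty$. It therefore passes through $D$ and through an inner tree attached at two points $c$ and $c+k$. At all other finite points of $D$, Lemma \ref{twig} applies. In particular, $Z_P$ has no zero or pole outside $\ZZ\cup\{c,c+k\}$. By \eqref{orders} and the hypothesis, $c\notin\ZZ$ and the roots of $P$ outside $\ZZ$ are $c,\dots,c+k-1$, all with the same multiplicity $m$. Write $P=A_c^{\,m}P_1$. Then
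\begin{equation}\label{ratio}
Z_P=\Big(\frac{\xi-c}{\xi-c-k}\Big)^mZ_{P_1}.
\end{equation}
Thus $Z_{P_1}$ has the same orders as $Z_P$ at the integers and order $0$ elsewhere, and $P_1$ is admissible.
\end{proof}

In case (iii), contracting the tree between $c$ and $c+k$ turns $D$ into a rational curve with one node. Near that node the family has an equation $ww'=q$. We call such an equation {\em normalized} if, on the two branches, $w$ and $w'$ agree to first order with $\zeta$ and $1/\zeta$, for some coordinate $\zeta$ on the normalization $\PP^1$ of the nodal curve. Since we may exchange $w,w'$ and rescale them by inverse constants without changing $q$, the choice of $\zeta$ is immaterial.

\begin{lem}\label{neck}
In case (iii), assume that $k=1$, and let $ww'=q(\tau)$ be a normalized equation. There is a constant $\kappa\neq0$, independent of the arc, such that
$$\lim_{\tau\to0}\frac{q^m}{t}=\kappa\,c\,\frac{Z_{P_1}(c+1)}{Z_{P_1}(c)}.$$
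\end{lem}

\begin{proof}
Take $\zeta=(\xi-c)/(\xi-c-1)$, so that $z=\zeta^mZ_{P_1}$ on $D$. Since $k=1$, all common roots of $P(\xi)$ and $P(\xi-1)$ are integers. So the tree joining $c$ and $c+1$ covers no line of \eqref{limit}, and it is contracted to the node of $N$. Lift a neighbourhood of it so that the tree goes to $\nu_0$. The branch of $D$ at $c$ goes to $R_0$, where $u_0=z$. The branch at $c+1$ goes to $R_{-1}$, where $v_0=1/(\kappa\,\gamma^*z)$ for a fixed constant $\kappa\neq0$.

The functions $u_0,v_0,\xi$ descend to the normal surface germ $ww'=q(\tau)$. They satisfy $u_0v_0=t\xi$, and $\xi$ is a unit with value $c$ at the node. Hence the divisor of $u_0/w^m$ is supported on the branch $w=\tau=0$, so that this function or its inverse is holomorphic. Along the other branch it tends to $Z_{P_1}(c)\neq0,\infty$. It is therefore a unit with that value at the node. In the same way, $v_0/(w')^m$ is a unit with value $1/(\kappa Z_{P_1}(c+1))$. The product of these two units is $t\xi/q^m$, and the formula follows.
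\end{proof}

\section{Irreducibility on a general $K3$ surface}\label{irreducibility}

We return to the variety $\W$ of Section \ref{limits}.

\begin{prop}\label{exit}
Let $o\in\W_0$. Suppose that $C_o$ contains $h-1$ distinct smooth fibres $F_2,\dots,F_h$ and a nodal fibre $N$ with multiplicity $n$, and that $\Lambda_N(o)$ has finite index $k$ in $H_1(N)$. Say that $d\geq1$ {\em occurs} if there are combs arbitrarily close to $o$ whose divisor is $C_o-dN+dF_1$, with $F_1$ a smooth fibre close to $N$. Then:
\begin{itemize}
\item[(i)] $d=k$ occurs;
\item[(ii)] if $k=1$, then $d=n$ occurs.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1: a surface through $o$.} For $2\leq i\leq h$, choose a local section of $\Y\to T$ through a point of $F_i\setminus\Gamma$. Asking the curves to meet these sections defines a subgerm of $(\W,o)$ of dimension at least $2$. Let $o'\neq o$ be a point of it with $t=0$. By Lemma \ref{continuity}, a map over $o'$ has a tooth of positive genus near each of $N,F_2,\dots,F_h$. As the genus is $h$, it has no other such tooth. Since $C_{o'}$ contains $F_2,\dots,F_h$, we get
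\begin{equation}\label{ends}
C_{o'}=C_o-dN+dF_1,
\end{equation}
with $F_1$ smooth and close to $N$. Moreover $d\geq1$, because $\W_0\to|L_0|$ is finite. So the points $o'$ are combs, and they form a set of dimension at most $1$. The subgerm is therefore a surface. Let $(\Sigma,o)$ be the normalization of one of its components; then $t\not\equiv0$ on $\Sigma$.

Proposition \ref{shapes} applies to every arc in $\Sigma$ centred at $o$ with $t\not\equiv0$. Indeed, if its curves have geometric genus $h$, their stable limit lies over $o$, so the tooth over $N$ has genus $1$ and the index is $k$. If they have smaller geometric genus, the tooth over $N$ has genus $0$, since those over $F_2,\dots,F_h$ have positive genus.

\smallskip
{\em Step 2: the function $q$.} Choose a germ of a divisor in $\Y$ transverse to $\Gamma$ at a general point. It marks one point on the source of every map over a point near $o$. For all maps over $o$, the marked source has the same stabilization $\overline X$. This is $\Gamma$ with the elliptic tails defined by the $\Lambda_{F_i}(o)$ and with a one-nodal rational tail at $\Gamma\cap N$ (if $h=1$, then $\Gamma$ is contracted). Since $\widehat\W\to\W$ is proper and birational and $\W$ is normal, the map to the coarse moduli space $\overline M_{h,1}$ descends to the germ $(\W,o)$. After replacing $\Sigma$ by a finite normal cover, we can lift it to a map from $\Sigma$ to the base of the universal deformation of $\overline X$.

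Let $ww'=q$ be a normalized equation of the universal curve at the nonseparating node of $\overline X$. We regard $q$ as a holomorphic function on $\Sigma$. It vanishes at $o$. It does not vanish at the other points with $t=0$, because the maps over a comb have no nonseparating node. Therefore $\{q=0\}$ contains an arc centred at $o$ with $t\not\equiv0$. The curves of this arc have geometric genus less than $h$. By Proposition \ref{shapes}(ii), its shape is $(1,P_0)$ with $P_0$ admissible.

\smallskip
{\em Step 3: the curve of shapes.} Write the curves parametrized by $\Sigma$ as $\sum a_j\sigma_j=0$ with $a_n=1$. By \eqref{ends}, the only common zero of $t,a_{n-1},\dots,a_0$ is $o$. Let $\Sigma'$ be the normalized closure of the graph of
$$\varphi=[t:a_{n-1}:\dots:a_0]:\ \Sigma\setminus\{o\}\longrightarrow\PP(1,1,2,\dots,n).$$
This is the normalized blow-up of the ideal generated by suitable powers of these functions. Its fibre $\E$ over $o$ is a compact curve on which $\varphi$ is finite. The set $\varphi(\E)$ consists of the shapes of the arcs in $\Sigma$ centred at $o$.

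By Proposition \ref{shapes}(i), only finitely many points of $\E$ have $\eta=0$. Let $E$ be an irreducible component of $\E$. All but countably many of its points fall under Proposition \ref{shapes}(iii), and there are only countably many pairs $(m,P_1)$. Hence, for one such pair $(m_E,P_E)$, the curve $\varphi(E)$ is the closure of the family $(1,A_c^{\,m_E}P_E)$. That is,
\begin{equation}\label{component}
\varphi(E)=\big\{(1,A_c^{\,m_E}P_E):c\in\CC\big\}\cup\big\{(0,\xi^{n-km_E}(\xi-1)^{km_E})\big\}.
\end{equation}

We claim that $d=km_E$ occurs. Take a point $e\in E$ with $\eta=0$. Near $e$, the locus $\eta=0$ in $\Sigma'$ is the zero set of one function, so it contains a curve germ through $e$. This germ is not contained in $\E$. Its other points are therefore combs as in \eqref{ends}, tending to $o$. At such a comb, the small roots of $\sum a_jy^j$ are $0$ and $y(F_1)$, with multiplicities $n-d$ and $d$. Hence $\varphi(e)=(0,\xi^{n-d}(\xi-1)^d)$, and $d=km_E$.

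\smallskip
{\em Step 4: proof of} (i). The shape $(1,P_0)$ of Step 2 lies on some $\varphi(E)$, so that $P_0=A_c^{\,m_E}P_E$ for some $c\in\CC$. As in \eqref{ratio},
$$\Pi Z_{P_0}=\Big(\frac{\xi-c}{\xi-c-k}\Big)^{m_E}\,\Pi Z_{P_E}.$$
Since $\Pi Z_{P_E}$ is a polynomial, the right side vanishes to order at least $m_E$ at $c$. The left side has simple roots. Thus $m_E=1$, and $d=k$ occurs.

\smallskip
{\em Step 5: proof of} (ii). Assume that $k=1$, and let $m$ be the largest of the $m_E$. Consider the meromorphic function $q^m/t$ on the open subset $\{\eta\neq0\}$ of $\Sigma'$. There $t$ vanishes only on $\E$. By Lemma \ref{neck}, $q^m/t$ has a finite limit along arcs through a very general point of any component of $\E$. So it has no polar divisor, and it is holomorphic by normality.

Choose $E$ with $m_E=m$. On $E\cap\{\eta\neq0\}$, the parameter $c$ is an affine function of $a_{n-1}/t$, and it takes every complex value by \eqref{component}. Lemma \ref{neck} shows that $q^m/t$ restricts there to $\kappa\Phi(c)$, where
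$$\Phi(c):=c\,\frac{Z_{P_E}(c+1)}{Z_{P_E}(c)}.$$
Hence the rational function $\Phi$ is a polynomial. Since $Z_{P_E}(\infty)=1$, we have $\Phi(c)=c+O(1/c)$ at infinity, and so $\Phi(c)=c$. The rational function $Z_{P_E}$ is then periodic, hence equal to $1$. In turn $P_E$ is periodic, hence equal to $1$. Comparing degrees gives $m=n$, and $d=n$ occurs.
\end{proof}

\begin{cor}\label{moves}
Suppose that $\W_0$ contains a comb of type $(G_1,\dots,G_h;n_1,\dots,n_{24})$, and fix $j$. Then $\W_0$ contains combs whose types differ from this one only in $G_1$ and $n_j$, in each of the following ways:
\begin{itemize}
\item[(i)] $G_1$ becomes cyclic;
\item[(ii)] if $G_1$ is cyclic, it becomes trivial;
\item[(iii)] if $G_1$ is cyclic, it stays cyclic and $n_j$ becomes $0$.
\end{itemize}
\end{cor}

\begin{proof}
Put $N=N_j$. For a smooth fibre $F_1$ close to $N$, the group $H_1(F_1)$ has a basis $\alpha,\beta$, where $\alpha$ is the vanishing cycle and $\beta$ maps to a generator of $H_1(N)$. Choose $\Lambda_1\subset H_1(F_1)$ with quotient $G_1$, and let $k$ be the index of its image in $H_1(N)$. If $G_1$ is cyclic, we take $\Lambda_1=\langle|G_1|\alpha,\beta\rangle$, so that $k=1$.

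Fix pairs $(F_i,\Lambda_i)$ with quotients $G_i$ for $i\geq2$, and let $F_1$ tend to $N$ along a ray, transporting $\Lambda_1$. Lemma \ref{types} provides combs with these data, and they accumulate at a point $o\in\W_0$. By Lemma \ref{continuity}, the group $\Lambda_N(o)$ has index $k$. So Proposition \ref{exit} applies, with $n=|G_1|+n_j$.

The combs it produces have the same $n_i$ for $i\neq j$. By Lemma \ref{continuity} they have the same $G_2,\dots,G_h$, and their first group $G_1'$ satisfies $G_1'/\langle\alpha\rangle\simeq\ZZ/k$. For $d=k$ this forces $G_1'\simeq\ZZ/k$, which gives (i) and (ii). For $k=1$ and $d=n$, the group $G_1'$ is generated by $\alpha$ and the divisor no longer contains $N$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g=2$, then $Y$ is a double plane branched along a smooth sextic. The variety $V_0(Y,L)$ is open in $|L|$, and $V_1(Y,L)$ is open in the dual curve of the sextic, so both are irreducible.

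Let $g\geq3$, and let $W$ be any component as in Section \ref{limits}. Start from any comb in $\W_0$. Applying Corollary \ref{moves}(i) and (ii) to each of its groups in turn, we make all of them trivial. Applying (iii) to $G_1$ for $j=1,\dots,24$, we then reach the type
$$\big(\ZZ/(\delta+1),0,\dots,0;\ 0,\dots,0\big).$$
Fix, independently of $W$, data $(F_i,\Lambda_i)$ of this type. They determine a unique stable map $f:X\to S$, made of $\Gamma$ and $h$ isogenies, and $f$ has no automorphisms. By Lemma \ref{types}, the point $[f]$ belongs to the image $\M_W\subset\M$ of $\widehat\W$, which is irreducible of dimension $h+1$.

The map $f$ is a local embedding, so its normal sheaf is the line bundle $N_f\simeq\omega_X\otimes f^*\omega_S^{-1}\simeq\omega_X$. The tangent space at $[f]$ to the central fibre of $\M$ is $H^0(N_f)$ (cf.\ \cite[\S2]{GHS}), which has dimension $h$. Hence the germ $(\M,[f])$ embeds in $\CC^{h+1}$. As it contains a germ of dimension $h+1$, it is smooth and coincides with the germ of $\M_W$. Thus $\M_W$ is the unique irreducible component of $\M$ through $[f]$. Since $\M_W$ determines $W$, there is only one component $W$, and the theorem follows from condition (b) in Section \ref{limits}.
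\end{proof}

\end{document}
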